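\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{(\mathcal E)}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\pf}{\noindent{\bf proof:} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}

\title{Abelian functional equations in several variables,\\ webs and periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract:} We describe the local solutions of the functional equations $\sum a_iF_i(U_i)=0$, where the coefficients $a_i$ are analytic and the $U_i$'s are analytic submersions of arbitrary ranks, with no assumption of general position. Outside a closed null set, every measurable solution is a combination of finitely many fixed analytic solutions, with arbitrary functions of common first integrals as coefficients. For algebraic data, the fixed solutions are integrals of algebraic functions, so they satisfy Fuchsian differential equations. Approximate solutions are close to exact ones, with linear bounds. This extends Pirio's theorem on planar rational webs to unknowns of any number of variables. We deduce a criterion for a web of any codimension to have finite rank, and a regularity theorem for linear superpositions.
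\end{quote}

\section{Introduction and notations}

\subsection{Introduction}

This paper deals with the functional equations
$$ a_1\,F_1(U_1)+a_2\,F_2(U_2)+\dots+a_N\,F_N(U_N)=0 \eqno{\E}$$
on an open set $X\subset\R^n$. The inner maps $U_i:X\to\R^{n_i}$ are real analytic submersions, the coefficients $a_i:X\to\C^q$ are analytic, and the unknowns $F_i$ are complex valued. We speak of the {\em algebraic case} when the $U_i$'s and the $a_i$'s are also algebraic functions, for instance rational ones.

The classical situation is $n=2$, $n_i=1$, $a_i=1$. It includes Cauchy's equation for the logarithm and the five term equation for the dilogarithm. For rational $U_i$'s defining a web, Pirio \cite[Theorem A]{P1} proved that measurable solutions are analytic off the singular locus of the web, that they satisfy linear differential equations with algebraic coefficients, and that they continue analytically over a Zariski open set. The continuation theorem was extended to webs of codimension one in any dimension in \cite{P2}. Recently Fazoli and Pereira \cite{FP} showed that the abelian relations of any web of codimension one on a projective manifold are Liouvillian. In all these results the unknowns are functions of one variable.

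Unknowns of several variables occur in cocycle equations, in the identities for multiple polylogarithms, and in the abelian relations of webs of higher codimension. Two new phenomena then appear. First, there may be arbitrary functions: the equation $F_1(t,x)+F_2(t,y)+F_3(t,xy)=0$ has the solutions $c(t)\cdot(\log x,\log y,-\log xy)$. Secondly, ellipticity, which gives analyticity in \cite{P1}, may fail even when there is no arbitrary function. The maps $(x,z)$ and $(y,z+xy)$ have a common conormal direction at every point of $\R^3$, although they have no common first integral.

Results are known under various additional hypotheses. J\'arai's regularity theory \cite{Ja} imposes rank conditions on the inner maps. Lehmann \cite{Le} bounds the rank of ``ordinary'' holomorphic webs, and Wang \cite{Wa} that of Legendrian webs. Christ \cite{Ch} treats an equation with two terms in $\R^3$ under a bracket condition. For linear projections along lines, Boman \cite{Bo} studies when the sums $\sum F_i(U_i)$ form a closed subspace of $L^p$. The work closest to ours is Austin's \cite{Au}. He describes the measurable solutions, modulo those of shorter equations, when the $U_i$'s are quotient homomorphisms of a compact abelian group. His method rests on translation invariance.

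We make no assumption on the relative position of the $U_i$'s. For a set $I$ of indices, let $U_I$ be a maximal system of independent functions, each of which is a function of $U_i$ for every $i\in I$. It is well defined near generic points, and it may be constant.

\medskip\noindent
{\bf Theorem A} {\em There is a closed set $\Sigma\subset X$ of measure zero with the following property. Near each $x\notin\Sigma$ there are finitely many analytic solutions $b_1,\dots,b_r$ of $\E$, and sets of indices $I_\nu$ outside which the components of $b_\nu$ vanish, such that the general solution of $\E$ is
$$ F=Bc:=c_1(U_{I_1})\,b_1+\dots+c_r(U_{I_r})\,b_r . $$
Precisely, $Bc$ is a solution for all functions $c_\nu$. Conversely, each neighbourhood $\Omega$ of $x$ contains a neighbourhood $\omega$ such that every measurable $F$ satisfying $\E$ almost everywhere on $\Omega$ equals $Bc$ almost everywhere on $\omega$, with $c$ measurable. If $F$ is $L^p$ $(1\le p\le\infty)$ or $C^k$ $(0\le k\le\infty)$, then $c$ can be taken in the same class.}

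\medskip\noindent
{\bf Theorem B} {\em In the algebraic case, the $b_\nu$'s can be chosen so that each of their components has the form
$$ y\longmapsto\int_{[0,1]^m}\rho(y,t)\,dt , $$
with $\rho$ algebraic, and analytic near $\{x\}\times[0,1]^m$.}

\medskip
Such integrals are relative periods of algebraic families. By the regularity theorem (\cite{Ni}, \cite[II.7]{De}), they continue along all paths avoiding an algebraic hypersurface, and their determinations have moderate growth and span a finite dimensional space. In particular they satisfy a Fuchsian equation in each variable. Thus all three conclusions of Pirio's theorem hold for the $b_\nu$'s.

The description in Theorem A is stable, both under small errors and under arbitrary errors on small sets.

\medskip\noindent
{\bf Theorem C} {\em In Theorem A, one can choose $\omega$ and a constant $C$ so that, for every measurable $F$, with $g=\sum a_iF_i(U_i)$, there are measurable $c$ and $c'$ satisfying}
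$$\int_\omega\min(1,|F-Bc|)\le C\int_\Omega\min(1,|g|),\qquad
\bigl|\omega\cap\{F\ne Bc'\}\bigr|\le C\,\bigl|\Omega\cap\{g\ne0\}\bigr| .$$

When no two inner maps have a common first integral, we obtain an explicit singular locus. Call a point {\em regular} if the $U_i$'s are submersions there and, for all $i\ne j$, the vector fields tangent to the fibres of $U_i$ or of $U_j$ span the tangent space together with their iterated brackets.

\medskip\noindent
{\bf Theorem D} {\em Let all the $a_i$'s equal $1$. Near a regular point, every measurable solution agrees almost everywhere with an analytic one. If the $U_i$'s are rational, this solution continues along every path of regular points of $\C^n$, and its components are combinations, with algebraic coefficients, of iterated integrals of algebraic $1$-forms.}

\medskip
For a planar web, the regular points are those outside the singular locus.

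The proof has three parts. In 2.2 and 2.3 we construct the $b_\nu$'s by differential algebra. In 2.4 we solve the equation with a right hand side, without loss of derivatives. In part 3 we pass to measurable functions, which need not be locally integrable. Part 4 contains the proof of Theorem D and two applications.

\medskip\noindent
{\bf remarks:} {\bf 1.} Several ideas are borrowed. Working modulo the solutions of shorter equations, and then studying the relations among these, is the strategy of \cite{Au}. Gabber's theorem is used as in Fernando \cite{Fe}. Smoothing along chains of fibres is a standard device for Radon transforms \cite{CNSW}, and chains are applied to a functional equation in \cite{Ch}. For codimension one, differential modules coming from several fibrations are studied in \cite{FP}.\\
{\bf 2.} We do not describe $\Sigma$ explicitly outside the setting of Theorem D. Nor do we treat equations which hold only on a set of small positive measure.

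\subsection{Notations}

A statement holds {\em at generic points} if it holds on an open set of full measure. To prove a local statement at generic points we may, finitely many times, replace $X$ by a small neighbourhood of a generic point. We do so without further notice.

Submersions with the same fibres are identified, and $V\le Y$ means that $V$ is a function of $Y$. The vector fields tangent to the fibres of the $U_i$'s, $i\in I$, and their brackets span a distribution of locally constant rank at generic points. Its leaves are the fibres of $U_I$. We put $U_\emptyset={\rm id}$. Let $\Lambda$ be the finite ordered set of all the $U_I$'s. It has greatest lower bounds $U_I\wedge U_J=U_{I\cup J}$, and a least element
$$Z=U_{\{1,\dots,N\}} .$$
We assume that the relations $V\le Y$ in $\Lambda$ hold on the whole of $X$, that each $V\in\Lambda$ is part of a coordinate system on $X$, and that the $a_i$'s are bounded. The coordinates attached to $Z$ are written $(z,w)$, with $Z=z$. In the coordinates attached to $U_i$, the translation by $s$ along the fibres of $U_i$ is written $\psi^i_s$. We call it a {\em move}.

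A {\em tuple} is a family $F=(F_i)$, where $F_i$ is a function of $U_i$. We regard $F_i$ as a function on $X$, and put $|F|=\max|F_i|$ and
$$AF=\textstyle\sum_i a_iF_i .$$
Tuples given near a point are extended to $X$ by cutting off each $F_i$ in $\R^{n_i}$. The operator obtained from $A$ by deleting the $i$-th term is $A^i$.

With the notations of Theorem A, put $V_\nu=U_{I_\nu}$. Since $V_\nu\le U_i$ for $i\in I_\nu$, the expression $Bc$ is a tuple, and $ABc=0$. Note that $B$ is an operator of the same kind as $A$, with coefficients $b_\nu$ and inner maps $V_\nu\in\Lambda$.

\section{General properties of the smooth solutions of $\E$}

\subsection{Preliminary remarks}

Neither measurability nor the exceptional set can be omitted from Theorem A. Non-measurable additive functions solve $F_1(x)+F_2(y)+F_3(x+y)=0$. The identity $\log|x|+\log|y|-\log|xy|=0$ gives a measurable solution near $(0,1)$ which is not analytic, although no two of its inner maps have a common first integral.

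We shall use the following form of the Chow--Rashevskii theorem.

\begin{lemma}\label{chain}
Let $x\in X$ and let $I$ be a set of indices.

{\rm(a)} There are $i_1,\dots,i_\ell\in I$ such that the map
$s\mapsto\gamma_s(x)=\psi^{i_\ell}_{s_\ell}\circ\dots\circ\psi^{i_1}_{s_1}(x)$,
with values in the fibre of $U_I$ through $x$, is a submersion at points $s^0$ arbitrarily close to $0$.

{\rm(b)} Let $\Gamma$ be an affine subspace through $x$, complementary to this fibre. Every $y$ near $x$ is the end of a chain of moves $\psi^i$, $i\in I$, which starts on $\Gamma$ and stays in a prescribed neighbourhood of $x$. Its vertices are analytic functions of $y$, and algebraic ones in the algebraic case.
\end{lemma}

\pf Choose the indices so that the generic rank of $s\mapsto\gamma_s(x)$ is maximal. Near a small $s^0$ where this rank is attained, the image is a submanifold. The fibres of each $U_i$, $i\in I$, are tangent to it, since otherwise one more move would increase the rank. Hence all brackets are tangent to it, which proves (a).

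The map $(y',s)\mapsto\gamma_{s^0}^{-1}\gamma_s(y')$, for $y'\in\Gamma$, sends $(x,s^0)$ to $x$ and is a submersion there. A local section gives (b). In the algebraic case we take the coordinates attached to the $U_i$'s, and this section, algebraic. \qed

By (b), any two points of a connected open subset of a fibre of $U_I$ are joined by a chain of moves inside that subset. Also, the first vertex in (b) is a function of $y$ with the same fibres as $U_I$. In the algebraic case we therefore take all the elements of $\Lambda$, and their coordinates, algebraic.

\subsection{A vanishing theorem}

Fix $p\in X$. Let $K$ be an algebraic closure of the field of meromorphic germs at $p$. In the algebraic case, use only the germs which are algebraic functions. For $V\in\Lambda$, let $T_V$ be the $K$-space of vector fields annihilating $V$, and let $D_V$ be the ring of differential operators generated by $K$ and $T_V$. Put
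$$D=D_Z,\qquad P_V=D/DT_V .$$
These rings are Noetherian, and $D_W$ is free over $D_V$ for $W\le V$.

A finitely generated $D$-module has a characteristic variety $\Ch$, which is a closed cone in $T_Z^*$. That of $P_V$ is the annihilator $N_V$ of $T_V$, and $N_W\subset N_V$ if and only if $W\le V$. By Gabber's theorem \cite{Ga}, the ideal of each irreducible component of a characteristic variety is stable under the Poisson bracket. On symbols of vector fields this is the Lie bracket, so
\begin{equation}\label{gab}
\text{a component contained in } N_V\cap N_Y \text{ is contained in } N_{V\wedge Y}.
\end{equation}

Let $\mathcal A$ be the additive category of finite sums of the $P_V$'s with the following morphisms. If $V\le Y$, the morphisms $P_Y\to P_V$ are the maps $1\mapsto a$, where $a\in K$ and $T_Ya=0$. Otherwise there is only the zero morphism.

We need all the modules obtained from $\mathcal A$ by taking kernels and cokernels. To keep track of them we use the free abelian category $\widehat{\mathcal A}$ on $\mathcal A$ (Freyd \cite{Fr}, Adelman \cite{Ad}). Its universal property is that, for each abelian category $\mathcal B$, restriction is an equivalence from exact functors $\widehat{\mathcal A}\to\mathcal B$ to additive functors $\mathcal A\to\mathcal B$.

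For $W\in\Lambda$ this defines exact functors $t_W$, from $\widehat{\mathcal A}$ to itself, and $r_W$, from $\widehat{\mathcal A}$ to finitely generated $D_W$-modules, by
$$t_WP_V=P_V,\quad r_WP_V=D_W/D_WT_V\quad(V\ge W),\qquad t_WP_V=0,\quad r_WP_V=0\quad(V\not\ge W).$$
There is a natural morphism $M\to t_WM$. We write $|M|$ for the $D$-module $r_ZM$. For $W\le V$ we have:
\begin{quote}
$(\star)$ The kernel and the cokernel of $r_WM\to r_Wt_VM=D_W\otimes_{D_V}r_VM$ are successive extensions of subquotients of the modules $D_W/D_WT_Y$ with $Y\ge W$ and $Y\not\ge V$.
\end{quote}
Indeed, modulo the Serre subcategory generated by these modules, the morphism is invertible for $M$ in $\mathcal A$, hence for all $M$.

\begin{lemma}\label{finite}
Let $\Lambda'\subset\Lambda$ and suppose that $\Ch|M|\subset\bigcup_{V\in\Lambda'}N_V$. Let $W\in\Lambda$ be such that no element of $\Lambda'$ is strictly greater than $W$.

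{\rm(a)} The module $r_WM$ is finite dimensional over $K$, and it is zero if $W\notin\Lambda'$.

{\rm(b)} In the algebraic case, $r_WM$ is unipotent: it is a successive extension of copies of $K$.
\end{lemma}

\pf (a) The variety $\Ch|t_WM|$ is the inverse image of $\Ch(r_WM)$ under the projection $T_Z^*\to T_W^*$. So each of its components contains the kernel $N_W$ of this projection. By $(\star)$, such a component lies in some $N_V$ with $V\in\Lambda'$ or $V\not\ge W$. The inclusion $N_W\subset N_V$ gives $V\ge W$, hence $V=W\in\Lambda'$. Thus $\Ch(r_WM)\subset\{0\}$, and it is empty if $W\notin\Lambda'$.

(b) Let $L$ be a simple subquotient of $r_WM$. For $Y\ge W$, say that $L$ is {\em trivial along} $Y$ if it has a $K$-basis annihilated by $T_Y$. Let $I$ be the set of $i$ such that $U_i\ge W$ and $L$ is trivial along $U_i$. Put $V=U_I\ge W$.

Regard $L$, near a generic point, as a flat connection along the fibres of $W$. Parallel transport along a move $\psi^i$, $i\in I$, is algebraic, because there is an algebraic horizontal basis along the fibres of $U_i$. Consider the fundamental matrix along the fibres of $V$ which is the identity on a transversal $\Gamma$. By Lemma \ref{chain}(b) it is algebraic. Hence $L$ is trivial along $V$.

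Suppose that $V\ne W$. Then $r_VM=0$ by (a). By $(\star)$, $L$ is a subquotient of $D_W/D_WT_Y$ for some $Y=U_J$ with $Y\ge W$ and $Y\not\ge V$. In coordinates adapted to both $W$ and $Y$, this module has a basis of monomials in the partial derivatives which is annihilated by $T_Y$. As a $D_Y$-module it is therefore a direct sum of copies of $K$, and so is $L$. Then $J\subset I$, so $Y\ge V$, a contradiction. Thus $V=W$ and $L\simeq K$. \qed

\begin{definition}
{\rm A {\em Poincar\'e module} at $x$ is a module $R$ over the germs at $x$ of analytic differential operators along the fibres of $Z$, such that the de Rham complex of $R$ along the fibres of each $W\in\Lambda$ is exact in positive degrees. In the algebraic case, only operators with algebraic coefficients are required to act.}
\end{definition}

Analytic germs and smooth germs are examples. So are the germs of families of smooth functions defined on a common neighbourhood of $x$, the index set being fixed.

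In the algebraic case, the germs described in Theorem B form a Poincar\'e module $\mathcal P$. Indeed $\mathcal P$ is stable under sums, products, derivatives and algebraic changes of coordinates. In coordinates centred at $x$, it is also stable under the partial integration
$$u\longmapsto\int_0^1y_j\,u(y_1,\dots,\tau y_j,\dots,y_n)\,d\tau .$$

Finitely many elements of $K$ can be regarded as analytic germs at any $x$ near $p$ outside a proper analytic subset. So any finite part of a free resolution of a finitely generated $D$-module makes sense at generic points $x$, and defines groups $\Ext^k(\,\cdot\,,R)$. In a bounded range of degrees, the independence of the resolution and the long exact sequences come from finitely many identities between matrices over $D$. They hold at generic points, and {\em the exceptional set does not depend on $R$}. The next statement is understood in this sense.

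\begin{prop}\label{van}
Let $M\in\widehat{\mathcal A}$ and $k\ge1$. At generic points, $\Ext^k(|M|,R)=0$ for every Poincar\'e module $R$.
\end{prop}

\pf We use induction on a downward closed subset $\Lambda'\subset\Lambda$ such that $\Ch|M|\subset\bigcup_{V\in\Lambda'}N_V$. The set $\Lambda$ always has this property, and if $\Lambda'=\emptyset$ then $|M|=0$.

Let $W$ be maximal in $\Lambda'$. By Lemma \ref{finite}, $r_WM$ is a flat connection of finite rank along the fibres of $W$. By the Spencer resolution, $\Ext^k(|t_WM|,R)$ is the de Rham cohomology, along these fibres, of the dual connection with coefficients in $R$. It vanishes for $k\ge1$. In the analytic case this is because the connection has an analytic horizontal basis, and in the algebraic case because it is unipotent.

Let $M'$, $M''$ and $\bar M$ be the kernel, the cokernel and the image of $M\to t_WM$. By $(\star)$, and since $\Ch|t_WM|\subset N_W$, each component of $\Ch|M'|$ or $\Ch|M''|$ lies in some $N_V\cap N_Y$ with $V\in\Lambda'$ and $Y\not\ge W$. By \eqref{gab} it lies in $N_{V\wedge Y}$, and $V\wedge Y\in\Lambda'\setminus\{W\}$. So the proposition holds for $M'$ and $M''$. The exact sequences
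$$\Ext^k(|t_WM|,R)\to\Ext^k(|\bar M|,R)\to\Ext^{k+1}(|M''|,R),$$
$$\Ext^k(|\bar M|,R)\to\Ext^k(|M|,R)\to\Ext^k(|M'|,R)$$
finish the proof. \qed

\subsection{Construction of the solutions $b_\nu$}

\begin{definition}
{\rm A finite family $B=(b_\nu,I_\nu)$ of non-zero analytic solutions on $X$, with $b_\nu$ supported in $I_\nu$, is {\em complete} if the following holds for every set $J$ of indices and every $y\in X$. Each neighbourhood $\Omega$ of $y$ contains a neighbourhood on which every smooth solution on $\Omega$ supported in $J$ equals $\sum_{I_\nu\subset J}c_\nu(V_\nu)b_\nu$, with smooth $c_\nu$'s.}
\end{definition}

A tuple {\em in $R$} is a family $(F_i)\in R^N$ such that $F_i$ is annihilated by the vector fields tangent to the fibres of $U_i$.

\begin{prop}\label{gen}
{\rm(a)} Near a generic point there is a complete family. In the algebraic case its components can be taken in $\mathcal P$.

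{\rm(b)} Let $R'\subset R$ be Poincar\'e modules at a generic point. If $F$ is a tuple in $R$ and $AF\in R'^q$, then $AF=AF'$ for a tuple $F'$ in $R'$.
\end{prop}

\pf Let $u_i$ be the generator of $P_{U_i}$. Let $M$ be the cokernel of the map $D^q=P_{\rm id}^q\to\bigoplus P_{U_i}$ given by the $q$ components of $\sum a_iu_i$. Then $\Hom(M,R)$ is the space of solutions in $R$. Proposition \ref{van} applies to $M$ and to all the kernels and cokernels formed below.

For (b), $F$ is a morphism $\bigoplus P_{U_i}\to R$ which sends the image of $D^q$ into $R'$. Since $\Ext^1(M,R')=0$, its restriction to this image extends to a morphism $F':\bigoplus P_{U_i}\to R'$.

We prove (a) by induction on $N$, the case $N=0$ being trivial. The module $M_i=M/Du_i$ corresponds to $A^i$. Let $E=\bigcap_iDu_i$ be the kernel of $M\to\bigoplus M_i$. Its characteristic variety lies in every $N_{U_i}$, hence in $N_Z=\{0\}$ by \eqref{gab}. So $E$ is finite dimensional, and it is unipotent in the algebraic case. The vanishing of $\Ext^1$ for the image and for the cokernel of $M\to\bigoplus M_i$ gives an exact sequence
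\begin{equation}\label{seq}
\textstyle\bigoplus_i\Hom(M_i,R)\longrightarrow\Hom(M,R)\longrightarrow\Hom(E,R)\longrightarrow0 .
\end{equation}
The connection $E$ has a fundamental system of solutions $\varphi_1,\dots,\varphi_e$ in analytic germs. In the algebraic case it has one in $\mathcal P$, obtained by successive integrations. Lift it by \eqref{seq} to solutions $b_1,\dots,b_e$ of $\E$ in the same class, and give them the index set $\{1,\dots,N\}$.

Now let $R$ be a module of families of smooth functions at any nearby point. An element of $\Hom(E,R)$ has the form $\sum c_k(Z)\varphi_k$, and it is the image of $\sum c_k(Z)b_k$. By \eqref{seq}, every solution in $R$ is such a sum plus solutions of the equations $A^iF=0$. So $b_1,\dots,b_e$, together with complete families for the $A^i$'s, form a complete family. A neighbourhood common to all the solutions on $\Omega$ is obtained by treating them as a single family. \qed

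From now on $B$ is a complete family on $X$. The expression ``near $x$'' will mean ``on a neighbourhood of $x$ which does not depend on $F$''.

\subsection{Resolution without loss of derivatives}

An {\em averaging operator} is an operator of the form
$$Tu(y)=\int_\Theta k(y,\theta)\,u(\phi_\theta(y))\,d\mu(\theta),$$
for $y$ in a small ball, where $\mu$ is a finite measure on a compact space and each $\phi_\theta$ is an open embedding with $Z\circ\phi_\theta=Z$. The functions $k$ and $\phi$ are smooth in $y$, and their $y$-derivatives of all orders are continuous in $(y,\theta)$. We allow $k$ to be a matrix, and we call $T$ {\em positive} if $k\ge0$.

We say that $T$ is {\em $\varepsilon$-small} if the $C^1$ distance from the $\phi_\theta$'s to the inclusion is uniformly less than $\varepsilon$. The phrase ``there is a small $T$'' means that there is an $\varepsilon$-small one for every $\varepsilon>0$, on a neighbourhood which depends on $\varepsilon$. Sums and composites of averaging operators are averaging operators. They act locally on $L^p$ and $C^k$, and they respect equality almost everywhere.

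An operator is {\em smoothing} if it has the form
$$Su(z,w)=\int\kappa(z,w,w')\,u(z,w')\,dw',$$
with $\kappa$ smooth and compactly supported in $w'$. It is an averaging operator, with $\phi_\theta(z,w)=(z,w+\theta)$. It is small near $x$ if it only uses values of $u$ close to $x$.

Apply Lemma \ref{chain}(a) to $I=\{1,\dots,N\}$. Fix a small $s^0$, and put $x_0=x$ and $x_k=\psi^{i_k}_{s^0_k}(x_{k-1})$. Given smooth probability densities $\chi_k$ supported close to $s^0_k$, put
$$\Pi_ku(y)=\int\chi_k(s)\,u(\psi^{i_k}_s(y))\,ds .$$
This operator takes functions near $x_k$ to functions near $x_{k-1}$, and it leaves the functions of $U_{i_k}$ unchanged.

\begin{lemma}\label{smooth}
There is $\delta>0$ with the following property. Suppose that $\chi_k$ is supported within $\delta$ of $s^0_k$, that $T_k$ is a $\delta$-small averaging operator defined near $x_{k-1}$, and that $S=T_1\Pi_1\cdots T_\ell\Pi_\ell$ is defined near $x$. Then $S$ is smoothing near $x$.
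\end{lemma}

\pf $Su(y)$ is the integral over $(\theta,s)$ of the value of $u$ at the point
$$\psi^{i_\ell}_{s_\ell}\circ\phi_{\theta_\ell}\circ\dots\circ\psi^{i_1}_{s_1}\circ\phi_{\theta_1}(y),$$
against a density which is smooth in $(y,s)$ and compactly supported in $s$. This point lies on the fibre of $Z$ through $y$. For small $\delta$, its derivative in $s$ is close to that of $\gamma_s(x)$ at $s^0$, so it is surjective onto the tangent space of the fibre. The direct image of a smooth compactly supported density by a submersion is smooth, and depends smoothly on parameters. Integration over $\theta$ gives the kernel $\kappa$. \qed

\begin{prop}\label{lin}
At a generic point $x$ there are small averaging operators $H$ and $H'$ such that, for every locally integrable tuple $F$,
$$F=HAF+BH'F\quad\text{near }x .$$
Here $HAF$ is a tuple, and the $\nu$-th component of $H'F$ is a function of $V_\nu$.
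\end{prop}

\pf Call $H$ an {\em inverse} of $A$ at $x$ if, for every smooth tuple $F$, $HAF$ is a tuple and $AHAF=AF$ near $x$. It suffices to show that every equation has a small averaging inverse at generic points. Indeed $F-HAF$ is then a smooth solution, so it has the form $Bc$ near $x$. We take $H'=H_B(1-HA)$, where $H_B$ is a sufficiently small inverse of $B$. The identity extends to integrable tuples by mollifying the $F_i$'s.

We construct $H$ by induction on $N$.

\step{Step 1: an inverse which loses derivatives.}
Fix $\varepsilon$. Let $R$ be the module of germs at $x$ of families of smooth functions indexed by the smooth tuples $F$. Let $R'$ consist of the families $(LAF)_F$, where $L$ is a finite sum $\sum\partial_w^\alpha T_\alpha$ and the $T_\alpha$'s are $\varepsilon$-small. This is a submodule.

In coordinates $y$ attached to $W\in\Lambda$, let $y_j$ be a coordinate along the fibres. Let $\xi$ be a smooth function of one variable which passes from $0$ to $1$ on a very short interval around $y_j(x)$. The operator
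$$J_ju(y)=\int\bigl(\xi(y_j+s)-1_{s>0}\bigr)\,u(y+se_j)\,ds$$
is an averaging operator near $x$, as small as we wish. It satisfies $\partial_jJ_j=1$ and commutes with the other partial derivatives. By the chain rule, the sums $\sum\partial_w^\alpha T_\alpha$ are the same as the sums $\sum T_\alpha\partial_w^\alpha$. So, given finitely many elements of $R'$, a sufficiently small $J_j$ maps them into $R'$. The usual proof of Poincar\'e's lemma, one variable at a time, now shows that $R'$ is a Poincar\'e module.

Proposition \ref{gen}(b), applied to the family $(F)_F$, gives an inverse $L=\sum\partial_w^\alpha T_\alpha$ of $A$.

\step{Step 2: an inverse modulo a smoothing operator.}
Take a chain $x_0,\dots,x_\ell$ as above, as close to $x$ as we wish. Given a smooth tuple $F$, we construct tuples $F^k$ near $x_k$ with $AF^k=AF$, starting from $F^\ell=F$.

Suppose that $F^k$ is constructed, and put $i=i_k$. By induction, $A^i$ has a small inverse $H_k$ at $x_{k-1}$. Let $F^{k-1}$ have $i$-th component $f=\Pi_kF^k_i$, and let its other components be
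$$H_k(AF-a_if).$$
We check that $AF^{k-1}=AF$. Since $B$ is complete, $F^k$ agrees near $x_k$ with a tuple $\tilde F=F+Bc$. This tuple is defined on the whole of $X$ and satisfies $A\tilde F=AF$. If the support of $\chi_k$ is small enough, then $f=\tilde F_i$ near $x_{k-1}$. So there $AF-a_if=A^i\tilde F$, and the claim follows for $H_k$ small enough.

The choices, made in decreasing order of $k$, do not depend on $F$. Combining the formulas and using Lemma \ref{smooth}, we get $F^0=H_0AF+SF$, with $H_0$ small and $S$ smoothing.

\step{Step 3.}
Carry out Step 2 inside the neighbourhood on which $L$ is an inverse, and apply it to the tuple $LAF$. It shows that $H=H_0+SL$ is an inverse of $A$. Each $S\partial_w^\alpha$ is smoothing, by integration by parts. Hence $H$ is a small averaging operator. \qed

\section{The measurable solutions of $\E$}

\subsection{A pointwise estimate}

Put $[u]=\min(1,|u|)$. Then $[u+v]\le[u]+[v]$ and $[\lambda u]\le\max(1,|\lambda|)\,[u]$. For an open set $\omega$, put
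$$\|u\|_\omega=\operatorname*{ess\,sup}_z\int_{\{w\,:\,(z,w)\in\omega\}}[u(z,w)]\,dw .$$
Let $T$ be a positive averaging operator on $\omega$ which only uses values in $\Omega$. Since the $\phi_\theta$'s preserve the fibres of $Z$, the inequality $[v]\le T[u]$ implies $\|v\|_\omega\le C\|u\|_\Omega$, after $\omega$ has been slightly shrunk. In this part all functions are measurable and all inequalities hold almost everywhere.

\begin{prop}\label{main}
Let $B$ be a complete family for $A$. At a generic point $x$ there is a small positive averaging operator $T$ such that, for every tuple $F$, there is $c$ with
$$[F-Bc]\le T[AF]\quad\text{near }x .$$
\end{prop}

\pf Let $d=\max n_i$. We use induction on $(d,N)$, in lexicographic order. Equations without terms are trivial. The inner maps of all the equations below lie in $\Lambda$, so their averaging operators preserve $Z$.

Suppose first that some $V_\nu$ has rank $d$. Choose $i\in I_\nu$ such that the component $b_{\nu i}$ does not vanish at generic points. Then $U_i$ and $V_\nu$ have the same fibres. Subtracting $(F_i/b_{\nu i})\,b_\nu$ from $F$ removes its $i$-th component, and we conclude by the result for $A^i$.

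We may thus assume that all the $V_\nu$'s have rank less than $d$. Put $B_1=B$, and choose a complete family $B_{k+1}$ for $B_k$, for $1\le k\le n+1$. By induction the proposition holds for the pairs $(B_k,B_{k+1})$ and for the $A^i$'s. We may assume that these statements, and Proposition \ref{lin}, hold at every point of $X$. In particular, for each $y\in X$ and each $i$, there is a small positive $T$ such that every $F$ admits a $c$ with
\begin{equation}\label{one}
[F-Bc]\le T\bigl([AF]+[F_i]\bigr)\quad\text{near }y .
\end{equation}

\step{Step 1.} {\em Let $\omega$ be a neighbourhood of a point $y$. There are a small positive $T_0$ and a constant $C$ such that every $F$ has a modification $F^0=F-Bc$ with}
\begin{equation}\label{two}
[F^0]\le T_0[AF]+C\|F\|_\omega\quad\text{near }y .
\end{equation}
Take a chain $x_0=y,\dots,x_\ell$ in $\omega$ as in 2.4, and put $F^\ell=F$. For $k=\ell,\dots,1$, apply \eqref{one} to $F^k$, at the point $x_{k-1}$ and with $i=i_k$. Call the modified tuple $F^{k-1}$. Since $[F^k_i]=\Pi_k[F^k_i]$, we get
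$$[F^{k-1}]\le T_k[AF]+T_k\Pi_k[F^k]\quad\text{near }x_{k-1}.$$
At each stage we choose $T_k$ and the support of $\chi_k$ so small that the preceding inequality can be substituted. This gives $[F^0]\le T_0[AF]+S[F]$. By Lemma \ref{smooth}, $S$ has a bounded kernel, which proves \eqref{two}.

\step{Step 2.} {\em Let $\omega$ be a neighbourhood of $y$. There are a small positive $T$ and $\eta>0$ such that, if $\|F\|_\omega\le\eta$, then $[F-Bc]\le T[AF]$ near $y$ for some $c$.}

Take $\eta=1/(2C)$ in \eqref{two}. Write $F^0=F'+F''$, where $F'_i=F^0_i\,1_{\{|F^0_i|\le1\}}$. Where $F''\ne0$ we have $[F^0]=1$, so \eqref{two} gives
$$1_{\{F''\ne0\}}\le2\,T_0[AF]\quad\text{near }y .$$
The tuple $F'$ is bounded by $1$. Hence
$$|AF'|\le C'[AF']\le C'\bigl([AF]+2\,T_0[AF]\bigr).$$
By Proposition \ref{lin}, $F^0-BH'F'=HAF'+F''$ near $y$. Since $H$ is dominated by a positive averaging operator, the last two inequalities prove the claim.

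\smallskip
It remains to remove the smallness of $\|F\|_\omega$. We shall do this by scaling $F$, which requires an estimate with the same neighbourhood on both sides.

Call a sequence $(u^m)$ {\em null at $y$} if $\|u^m\|_\omega\to0$ for some neighbourhood $\omega$ of $y$. Call $y$ {\em good} for a sequence of tuples $(F^m)$ if $(F^m-Bc^m)$ is null at $y$ for some sequence $(c^m)$.

\step{Step 3.} {\em Each neighbourhood $\Omega$ of $x$ contains a neighbourhood $\Omega_1$ with this property: if all the points of $\Omega$ are good for $(F^m)$, then a single sequence $(c^m)$ makes $(F^m-Bc^m)$ null at all the points of $\Omega_1$.}

For $V\in\Lambda$, let $\mathcal Q^V$ be the sheaf on $X$ of germs of sequences of functions of $V$, modulo null sequences. It is the inverse image under $V$ of the sheaf $\mathcal Q_V$ defined in the same way on $V(X)$. On $V(X)$, both the sequences and the null sequences form modules over the continuous functions. So $\mathcal Q_V$ has no higher cohomology on open sets, and its sections are represented by sequences.

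On a box $O$ in the coordinates attached to $V$, homotopy invariance of sheaf cohomology \cite[2.7]{KS} gives
\begin{equation}\label{box}
H^j(O,\mathcal Q^V)=H^j(V(O),\mathcal Q_V).
\end{equation}
Say that $H^j(\mathcal G)$ {\em dies} if each neighbourhood of $x$ contains a smaller one such that the restriction map on $H^j(\,\cdot\,,\mathcal G)$ is zero. By \eqref{box}, $H^j(\mathcal Q^V)$ dies for $j\ge1$.

Let $\mathcal Q_k$ be the direct sum of the sheaves $\mathcal Q^V$ over the inner maps of $B_k$, and let $\mathcal S_k$ be its image under $B_k$. The proposition for $(B_k,B_{k+1})$ shows that
$$0\to\mathcal S_{k+1}\to\mathcal Q_k\to\mathcal S_k\to0$$
is exact for $1\le k\le n+1$. Every sheaf on an open subset of $\R^n$ has $H^{n+1}=0$. By descending induction on $k$, the long exact sequences show that $H^{k-1}(\mathcal S_k)$ dies for $2\le k\le n+2$.

In particular $H^1(\mathcal S_2)$ dies. So all the sections of $\mathcal S_1$ over $\Omega$ lift to $\mathcal Q_1$ over a fixed smaller neighbourhood. By \eqref{box} with $j=0$, the lifts are represented by sequences $(c^m)$ on a still smaller fixed neighbourhood $\Omega_1$. A sequence for which all the points of $\Omega$ are good is a section of $\mathcal S_1$, so the claim follows.

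\smallskip
Now put $x=(0,0)$ in the coordinates $(z,w)$. Take a small box $\Omega=\Delta\times G$ around $x$, and then a box $\omega=\Delta'\times G'$ around $x$ which is relatively compact in $\Omega_1$.

\step{Step 4.} {\em There is $\eta_0>0$ with the following property. For each $\eta>0$ there is $\eta'>0$ such that, if $\|F\|_\omega\le\eta_0$ and $\|AF\|_\Omega\le\eta'$, then $\|F-Bc\|_\omega\le\eta/2$ for some $c$.}

Apply Step 2 at each point of $\overline{\Delta'}\times\{0\}$, with the neighbourhood $\Delta\times G'$ and with operators which only use values in $\Omega$. Finitely many of the resulting neighbourhoods cover this compact set. Let $\eta_0$ be the least of the corresponding thresholds.

Let $\|F^m\|_\omega\le\eta_0$ and $\|AF^m\|_\Omega\to0$. It suffices to find $(c^m)$ with $\|F^m-Bc^m\|_\omega\to0$. Multiplication by a function of $z$ preserves tuples and commutes with $A$ and $B$. So we may assume that $F^m=0$ for $z\notin\Delta'$. Then all the points $(z,0)$ of $\Omega$ are good, by Step 2 if $z\in\overline{\Delta'}$ and trivially otherwise.

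Suppose that $(F^m-Bc^m)$ is null at $y'$, and that $y\in\Omega$ is obtained from $y'$ by a move $\psi^i$. The $i$-th component of this sequence is a function of $U_i$, so it is null at $y$ too. By \eqref{one}, $y$ is good. By Lemma \ref{chain}(b), all the points of $\Omega$ are therefore good. Step 3 and the compactness of $\overline\omega$ give the required sequence $(c^m)$.

\step{Step 5: conclusion.}
Let $\eta\le\eta_0$ be a threshold for Step 2 at $x$, with the neighbourhood $\omega$. Let $\eta'$ be given by Step 4.

Suppose first that $\|AF\|_\Omega\le\eta'$ and that $\|2^{-k}F\|_\omega\le\eta$ for some $k\ge0$. If $\|2^{-j}(F-Bc)\|_\omega\le\eta$ with $j\ge1$, Step 4 gives $c'$ with $\|2^{-j}(F-Bc')\|_\omega\le\eta/2$. Then $\|2^{1-j}(F-Bc')\|_\omega\le\eta$. After $k$ steps we obtain $\|F-Bc\|_\omega\le\eta$. Step 2 now gives the estimate, with an operator which does not depend on $k$.

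For a general $F$, let $\Delta_\infty$ be the set of $z\in\Delta$ such that $\int_G[AF]\,dw>\eta'$. By dominated convergence, the rest of $\Delta$ is, up to a null set, a disjoint union of sets $\Delta_k$ on which $\int_{G'}[2^{-k}F]\,dw\le\eta$. The preceding case applies to each tuple $1_{\Delta_k}(z)F$. The resulting coefficients can be glued, because $Z\le V_\nu$. Over $\Delta_\infty$ we take $c=0$ and use
$$[F]\le1\le\frac1{\eta'}\int_G[AF(z,w')]\,dw' .$$
The right hand side is dominated by a positive averaging operator applied to $[AF]$, and this operator is small when $\Omega$ is small. \qed

\subsection{Proofs of Theorems A, B and C}

Take the family $B$ of Proposition \ref{gen}, which has the form required in Theorem B. Consider the points at which Proposition \ref{lin} holds for $A$, and Proposition \ref{main} holds for both $A$ and $B$. They contain an open set of full measure, whose complement we take as $\Sigma$. Choose operators which only use values in $\Omega$.

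If $AF=0$ on $\Omega$, Proposition \ref{main} gives $F=Bc$ near $x$. If $F$ is moreover $L^p$ or $C^k$, Proposition \ref{lin} gives $F=BH'F$, and $H'F$ is in the same class. This proves Theorems A and B. Integrating Proposition \ref{main} gives the first inequality of Theorem C.

For the second, let $E=\Omega\cap\{AF\ne0\}$. Apply Proposition \ref{main} to $2^kF$, for each $k\ge0$. On a fixed neighbourhood $\omega_1$ we obtain
$$[2^k(F-Bc^k)]\le T1_E .$$
The set $E_1=\omega_1\cap\{T1_E\ge1\}$ has measure $O(|E|)$. On $\omega_1\setminus E_1$ we have $|F-Bc^k|\le2^{-k}$, and hence $|B(c^{k+1}-c^k)|\le2^{1-k}$.

Let $T'$ be an operator given by Proposition \ref{main} for $B$, defined on $\omega\subset\omega_1$ and using only values in $\omega_1$. Fix $\lambda>0$ with $2\lambda\,T'1\le1/4$. Applying that proposition to $\lambda2^k(c^{k+1}-c^k)$, we find $e^k$ such that
$$Be^k=B(c^{k+1}-c^k),\qquad[\lambda2^ke^k]\le\tfrac14+T'1_{E_1}\quad\text{on }\omega .$$
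The set $E_2=\omega\cap\{T'1_{E_1}\ge1/2\}$ has measure $O(|E|)$, and $|e^k|\le2^{-k}/\lambda$ on $\omega\setminus E_2$. Put $c'_\nu=c^0_\nu+\sum_ke^k_\nu$ where this series converges, and $c'_\nu=0$ elsewhere. This is a function of $V_\nu$, and $F=Bc'$ on $\omega\setminus(E_1\cup E_2)$. \qed

\section{Applications to web theory and to linear superpositions}

\subsection{Webs of arbitrary codimension}

\begin{coro}
At $x\notin\Sigma$, the germs of measurable solutions, taken modulo null functions, form an infinite dimensional space if and only if some non-zero analytic solution is supported in a set $I$ with $U_I$ non-constant. Otherwise all these germs are analytic.
\end{coro}

\pf Such a solution can be multiplied by any function of $U_I$. If there is none, all the $V_\nu$'s are constant, and the $b_\nu$'s span the space of solutions. \qed

An abelian relation of degree $p$ of a web is an identity $\sum U_i^*\alpha_i=0$ between $p$-forms, which we do not require to be closed. It is an equation $\E$ in the coefficients of the $\alpha_i$'s. So, at generic points, the $p$-rank of an analytic web of any codimension is infinite exactly when some subweb has both a non-constant common first integral and a non-zero abelian relation of degree $p$.

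\medskip\noindent
{\bf proof of Theorem D:} We work on an open set of regular points. Each $I_\nu$ has at least two elements, so each $V_\nu$ is constant. By Theorem A, a measurable solution is almost everywhere equal to an analytic one near generic points.

Let $S_i$ be the set of points near which $F_i$ is not almost everywhere equal to an analytic function. It is closed, nowhere dense, and stable under the moves $\psi^i$. By the equation, no point belongs to exactly one $S_i$. Suppose that $S=\bigcup S_i$ is not empty, and choose a point of $S$ which belongs to the least number of $S_i$'s. Near this point, all the $S_i$'s containing it coincide with $S$. So $S$ is locally stable under the moves attached to two different indices. By Lemma \ref{chain}(b) it has interior points, a contradiction.

Now let the $U_i$'s be rational. In the module $M$ of 2.3 we have $Du_i\subset\sum_{j\ne i}Du_j$. So $\Ch M$ lies in the union of the $N_{U_i}\cap N_{U_j}$, $i\ne j$, and hence in $\{0\}$ by \eqref{gab}. By Lemma \ref{finite}, $M$ is finite dimensional and unipotent. Thus the $F_i$'s are combinations, with algebraic coefficients, of the entries of a vector $v$ with $dv=\Theta v$, where $\Theta$ is a strictly triangular matrix of algebraic $1$-forms. These entries are sums of iterated integrals.

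The module $M$ is defined over $\C(x_1,\dots,x_n)$. So the holomorphic solutions form a local system outside an algebraic hypersurface $Y$. Let $y$ be a regular point which is a general point of a component of $Y$. By the bracket condition, at most one of the foliations is tangent to this component.

If the $i$-th foliation is transverse to $Y$ at $y$, choose coordinates in which $Y=\{w_1=0\}$ and $\partial/\partial w_1$ is tangent to the fibres of $U_i$. Every determination of $F_i$ is independent of $w_1$, so it extends across $Y$. The remaining component extends by the equation. Hence the solutions form a local system on the set of regular points minus a subset of codimension at least two. Removing such a subset from a ball leaves it simply connected. By Hartogs' theorem the solutions form a local system on the whole set of regular points. \qed

\noindent
{\bf remark:} In \cite{P1} the equation holds everywhere and the solutions are analytic everywhere. For a planar web this follows from Theorem D. Subtract the analytic solution, so that all the $F_j$'s vanish almost everywhere. On any fibre of $U_i$ the other $U_j$'s are local coordinates, so the other components vanish at almost every point of that fibre. The equation then gives $F_i=0$ on it.

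\subsection{Regularity of linear superpositions}

\begin{coro}
Let $g$ be of class $C^k$, $0\le k\le\infty$, or analytic. Suppose that $g=\sum a_iF_i(U_i)$ almost everywhere, with measurable $F_i$'s. Then near each point outside a closed null set, which does not depend on $g$, there is such a representation in which the $F_i$'s have the same regularity as $g$.
\end{coro}

\pf Multiplying by a constant, we may assume that $T[g]\le1/2$ in Proposition \ref{main}. Then $F-Bc$ is bounded near $x$. By Proposition \ref{lin}, $Hg=HA(F-Bc)$ is a tuple and $AHg=g$. It is of class $C^k$ when $g$ is. If $g$ is analytic, apply Proposition \ref{gen}(b) to the analytic germs inside the smooth ones. \qed

\end{document}
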